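\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\numberwithin{lemma}{section}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cn}{cn}
\DeclareMathOperator{\dn}{dn}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}

\title{Billiard tables with finitely many rational caustics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The known local versions of the Birkhoff conjecture recognize an ellipse by infinitely many rational caustics. We prove that finitely many are enough. For every non-circular ellipse there is a number $Q$ such that any nearby, sufficiently smooth table which has the rational caustics of periods at most $Q$ is an ellipse. Except for the caustic of period three, the caustics used may be taken arbitrarily close to the boundary. The proof compares the finite groups generated by the symmetries of the ellipse and by the billiard map on different caustics. As an application, finitely many caustics single out the ellipses in any compact family of centrally symmetric tables that contains no circle.
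\end{abstract}

\section{Introduction and Main Results}

\subsection{Background}

A \emph{table} is a closed planar curve, at least $C^2$-smooth, with positive curvature. We collect here the classical facts that will be used.

\begin{enumerate}
\item \textbf{Rational caustics}: Let $t=p/q\in(0,\frac12)$ be in lowest terms. We say that a table has a \emph{$t$-caustic} if its billiard map has a rotational invariant curve consisting of periodic points of rotation number $t$. We do not require the envelope of the corresponding chords to be convex. For a $2\pi$-periodic parametrization $\gamma$ of the table, a \emph{polygon of type $t$} has vertices $\gamma(x_j)$, where
\[0\le x_{j+1}-x_j\le2\pi\,,\qquad x_q=x_0+2\pi p\,.\]
By Aubry--Mather theory \cite{Ban}, a $t$-caustic exists if and only if every point of $\gamma$ is a vertex of a longest polygon of type $t$.

\item \textbf{Elliptic billiards}: Let $E$ be the ellipse $P(x)=(a\sin x,b\cos x)$, where $a>b$, and let $e\in(0,1)$ be its eccentricity. The confocal ellipse with squared semiaxes $a^2-\lambda^2$, $b^2-\lambda^2$, where $0<\lambda<b$, is a caustic. Put
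\[m=\frac{a^2-b^2}{a^2-\lambda^2}\in(e^2,1)\,,\qquad
\tau(x,m)=\frac1{K}\int_0^x\frac{dy}{\sqrt{1-m\sin^2y}}\,,\]
where the complete elliptic integral $K=K(m)$ makes $\tau(\frac\pi2,m)=1$. The chords tangent to this caustic define a circle map $g_t$, which is the shift
\begin{equation}\label{eq shift}
\tau\longmapsto\tau+4t \pmod 4\,.
\end{equation}
Here $t\in(0,\frac12)$ is the rotation number (see \cite{CF,PR}). The horizontal and the vertical tangents to the caustic give
\begin{equation}\label{eq rotation}
\tau\Big(\arcsin\frac\lambda b,m\Big)=2t\,,\qquad \tau\Big(\arcsin\frac e{\sqrt m},m\Big)=1-2t\,.
\end{equation}
The function $\tau(x,m)$ decreases in $m$ for $0<x<\frac\pi2$. Hence the second equality shows that $m=m(t)$ is analytic with $m'(t)>0$. By the first one, $m(t)$ extends to an even analytic function near $t=0$, with $m(0)=e^2$ and $m''(0)>0$. We write $\tau_t(x)=\tau(x,m(t))$.

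\item \textbf{Orbit sums}: For $t=p/q$ and a $2\pi$-periodic function $f$, set
\[S_tf(x)=\sum_{j=0}^{q-1}f(g_t^jx)\,.\]
This operator depends on the ellipse only through $e$. The tables close to $E$ can be written as
\begin{equation}\label{eq graph}
\gamma_f(x)=P(x)+f(x)AP(x)\,,\qquad A=\operatorname{diag}(a^{-2},b^{-2})\,.
\end{equation}
To first order in $f$, the $t$-caustic survives exactly when $S_tf$ is constant \cite{PR}.
\end{enumerate}

\subsection{Formulation of The Results}

The Birkhoff conjecture states that integrable tables are ellipses. Avila, De Simoi and Kaloshin \cite{ADK} proved a local version near ellipses of small eccentricity, and Kaloshin and Sorrentino \cite{KS} proved it near all ellipses. Both papers assume the $\frac1q$-caustics for all $q\ge3$. Caustics near the boundary are used in \cite{HKS,Kov}. Recently Huang \cite{Hu} treated tables near a non-circular ellipse which have all the rational caustics in a prescribed interval. Globally, Bialy and Mironov \cite{BM} proved the conjecture for centrally symmetric tables foliated up to the $\frac14$-caustic, and a proof for tables foliated near the boundary has been announced in \cite{OAI}. Each of these results needs infinitely many invariant curves.

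One rational caustic is not enough: the tables that have it form an infinite-dimensional family \cite{BZ}. It has remained open whether some finite collection is enough, even locally. The question of how many rational caustics can be preserved together is raised in \cite[Question 1]{KK} and in \cite{KR}. For two caustics it is Question 4.7 of \cite{BMMT}. The closest results known to us impose strong restrictions on the perturbation. Deformations of the circle are studied in \cite{KK}, and perturbations of an ellipse given by entire functions in \cite{PR}. Bialy and Tsodikovich \cite{BT} proved that a single caustic of period $q$ forces a table with rotational symmetry of order $q$ to be a circle.

We settle the local question at every non-circular ellipse, with no symmetry or analyticity assumption on the table.

\begin{theorem}\label{thm main}
Let $E$ be a non-circular ellipse and let $0<\rho<\frac12$. There exist integers $k,Q$ and $\varepsilon>0$ with the following property. Suppose that a $C^k$-smooth table $\gamma$ is $\varepsilon$-close to $E$ in the $C^k$ norm, and has a $\frac13$-caustic and a $\frac pq$-caustic for each $\frac pq\in(0,\rho)$ with $q\le Q$. Then $\gamma$ is an ellipse.
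\end{theorem}

The new ingredient is the following estimate. It implies that finitely many caustics leave only a finite-dimensional space of infinitesimal deformations. We write $\|\cdot\|$ for the uniform norm.

\begin{theorem}\label{thm estimate}
Let $e_0\in(0,1)$ and let $I\subset(0,\frac12)$ be a non-empty open interval. There exist a finite set $\mathcal S$ of rational numbers in $I$, an integer $r\ge2$ and a constant $C$ such that, for all $e$ close enough to $e_0$ and all $2\pi$-periodic $f\in C^r$,
\[\|f^{(r)}\|\le C\Big(\|f\|_{C^{r-1}}+\sum_{t\in\mathcal S}\|(S_tf)^{(r)}\|\Big)\,.\]
\end{theorem}

The assumption $e_0>0$ is necessary. For the circle, $S_t$ annihilates $\cos nx$ whenever the denominator of $t$ does not divide $n$.

We also need an infinitesimal rigidity statement involving infinitely many caustics. Statements of this kind underlie \cite{KS,Kov}. We include a direct proof of the form that we use.

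\begin{theorem}\label{thm linear}
Let $e\in(0,1)$, $0<\rho<\frac12$, and let $f$ be continuous and $2\pi$-periodic. If $S_tf$ is constant for $t=\frac13$ and for all rational $t\in(0,\rho)$, then $(1-e^2\sin^2x)f(x)$ is a trigonometric polynomial of degree at most two.
\end{theorem}

These five-dimensionally many functions are the deformations of $E$ among ellipses.

Our argument has a feature in common with \cite{BT}. On a curve of periodic orbits the billiard map has finite order, and it is compatible with the symmetries of the table. In a suitable parameter they all become affine maps, and rigidity is a question about a linear equation with constant coefficients. In \cite{BT} the symmetry is so large that one curve suffices. An ellipse has only four symmetries, but for each $t=p/q$ with $q$ odd they generate, together with $g_t$, a dihedral group of order $4q$. This group acts affinely in the parameter $\tau_t$, and the parameter changes with $t$. We show that a failure of Theorem \ref{thm estimate} must concentrate on the mirrors of these groups. We then show that the reflections coming from three nearby caustics are incompatible.

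Two devices are borrowed. The limit in Lemma \ref{lem weight} is a relaxed upper limit, as in the theory of viscosity solutions \cite{BP}. The loop of six reflections at the end of Section \ref{sec estimate} is a closure test of the kind used in web geometry. The proof is by compactness and gives no explicit values of $k$ and $Q$.

\subsection{Compact Families}

Theorem \ref{thm main} turns a global rigidity theorem into a statement about finitely many caustics.

\begin{corollary}\label{cor compact}
Let $\mathcal K$ be a set of centrally symmetric $C^\infty$ tables which is compact in the $C^\infty$ topology and contains no circle. There is $Q$ such that every table in $\mathcal K$ which has a $\frac pq$-caustic for each $\frac pq\le\frac13$ with $q\le Q$ is an ellipse.
\end{corollary}

\begin{proof}
Otherwise there are non-elliptic $\gamma_n\in\mathcal K$, converging to some $\gamma\in\mathcal K$, such that $\gamma_n$ has these caustics for $q\le n$. The description by longest polygons passes to the limit. So $\gamma$ has a $t$-caustic for every rational $t\le\frac13$.

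Limits of these curves are invariant Lipschitz graphs, and they realize all the irrational rotation numbers below $\frac13$. A rotational invariant curve is determined by its rotation number if this number is irrational, or if it is the rotation number of a curve of periodic points \cite{Ban}. Hence there are no gaps between the curves, and they foliate the region between the boundary of the phase cylinder and the $\frac14$-caustic. The theorem of \cite{BM} says that a centrally symmetric table with a $\frac14$-caustic and such a foliation is an ellipse. Thus $\gamma$ is a non-circular ellipse, and Theorem \ref{thm main} with $\rho=\frac13$ gives a contradiction for large $n$.
\end{proof}

If the result announced in \cite{OAI} is used in place of \cite{BM}, the same proof removes the symmetry assumption. Nothing else here depends on that result.

Theorems \ref{thm estimate}, \ref{thm linear} and \ref{thm main} are proved, in this order, in Sections \ref{sec estimate}, \ref{sec linear} and \ref{sec main}. Section \ref{sec questions} lists what remains open.

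\section{High derivatives - proof of Theorem \ref{thm estimate}}\label{sec estimate}

Throughout this section we assume that Theorem \ref{thm estimate} is false for some $e_0$ and $I$. Unless stated otherwise, all objects refer to $e=e_0$. Put
\[z=\sin^2x\,,\qquad \varphi(z,m)=-\tfrac12\log(1-mz)\,,\qquad \varphi_t(x)=\varphi(\sin^2x,m(t))\,.\]
By \eqref{eq shift},
\begin{equation}\label{eq derivative}
\log (g_t^j)'(x)=\varphi_t(x)-\varphi_t(g_t^jx)\,.
\end{equation}
We first reduce the problem to one about a single function on a quarter of the ellipse.

\begin{lemma}\label{lem weight}
There is an upper semicontinuous function $W:[0,\frac\pi2]\to[-\infty,0]$, not identically $-\infty$, with the following property. Let $t=p/q\in I$ with $q$ odd, not necessarily in lowest terms, and let $W(x)>-\infty$. Then there is $y\in[0,\frac\pi2]$ such that
\begin{equation}\label{eq partner}
W(y)-\varphi_t(y)\ge W(x)-\varphi_t(x)\,,
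\end{equation}
and, for one of the two signs,
\begin{equation}\label{eq lattice}
\tau_t(y)\pm\tau_t(x)\in\tfrac2q\Z\setminus2\Z\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal S_n$ be the set of fractions in $I$ with odd denominator at most $n$. For $t\in\mathcal S_n$, the chain rule gives
\[\Big|(S_tf)^{(n)}(x)-\sum_j\big((g_t^j)'(x)\big)^nf^{(n)}(g_t^jx)\Big|\le C_n\|f\|_{C^{n-1}}\,,\]
uniformly for $e$ near $e_0$. The theorem fails for $r=n$, $\mathcal S=\mathcal S_n$, any constant, and any neighborhood of $e_0$. Hence there are eccentricities $e_n\to e_0$ and continuous functions $F_n=f_n^{(n)}$ with $\|F_n\|=1$ and
\begin{equation}\label{eq small}
\Big|\sum_j\big((g_{t,n}^j)'(x)\big)^nF_n(g_{t,n}^jx)\Big|\le\exp(-n^2)
\end{equation}
for all $x$ and all $t\in\mathcal S_n$. Here $g_{t,n}$ corresponds to $e_n$, and $g_{t,n}\to g_t$ in $C^1$ for each $t$. Define
\[w(x)=\limsup_{n\to\infty,\ x'\to x}\frac1n\log|F_n(x')|\,.\]
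This function is upper semicontinuous, and its maximum is $0$.

It is enough to consider $t=p/q$ in lowest terms, since \eqref{eq lattice} persists when $q$ is replaced by a multiple. Let $w(x)>-\infty$, and take a sequence realizing $w(x)$. Along it, the term $j=0$ in \eqref{eq small} is much larger than the right hand side. So some other term is at least $\frac1{2q}$ times as large in absolute value. We pass to a subsequence on which its index $j$ is fixed. By \eqref{eq derivative},
\[w(g_t^jx)-\varphi_t(g_t^jx)\ge w(x)-\varphi_t(x)\,,\qquad 0<j<q\,.\]

For $x\in[0,\frac\pi2]$ let $W(x)$ be the maximum of $w$ over the four points $\pm x$, $\pi\pm x$. Apply the last inequality at a point where this maximum is attained, and move the resulting point to $y\in[0,\frac\pi2]$ by a symmetry. The symmetries preserve $\varphi_t$ and act by $\tau_t\mapsto\pm\tau_t$ modulo $2$. This gives \eqref{eq partner}, and also \eqref{eq lattice}, because $4jp/q\notin2\Z$ for odd $q$.
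\end{proof}

We will show that no such $W$ exists. The next lemma locates the maxima of $W-\varphi_t$ on the mirrors.

\begin{lemma}\label{lem mirror}
For almost every $t_0\in I$, the function $W-\varphi_{t_0}$ has a unique maximum point $x_0$, which lies in $(0,\frac\pi2)$. Moreover:
\begin{enumerate}
\item The function $\psi=W-\varphi_{t_0}-\max(W-\varphi_{t_0})$ satisfies $\psi(x)\le-c_0(x-x_0)^2$ for some $c_0>0$.
\item $\tau_{t_0}(x_0)=st_0+c$ for some integers $s\neq0$ and $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Regard $W$ as a function of $z\in[0,1]$, and let $Z(m)$ be the set of maximum points of $W-\varphi(\cdot,m)$. Since $\varphi_{zm}>0$, we have $z'\le z$ whenever $z\in Z(m)$, $z'\in Z(m')$ and $m<m'$. A monotone function is differentiable almost everywhere. So for almost every $m_0=m(t_0)$ the set $Z(m_0)$ is a single point $z_0$, and there is a number $\ell$ such that
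\begin{equation}\label{eq differentiable}
z=z_0+\ell(m-m_0)+o(m-m_0)\quad\text{uniformly for } z\in Z(m)\,.
\end{equation}

Suppose that $Z(m(t))=\{0\}$ for two values of $t\in I$. Then the same holds between them, in particular for a fraction with odd denominator. Lemma \ref{lem weight} with $x=0$ then gives $y=0$, contrary to \eqref{eq lattice}. The case $Z(m(t))=\{1\}$ is the same. We may therefore assume that $0<z_0<1$, and also that $t_0$ is irrational.

To prove the first item, put
\[\Delta(z,m)=\varphi(z,m)-\varphi(z,m_0)-\varphi(z_0,m)+\varphi(z_0,m_0)\,.\]
For $m$ near $m_0$, this is $(z-z_0)(m-m_0)$ times a factor lying between two positive constants. Every $z_m\in Z(m)$ maximizes $\psi-\Delta(\cdot,m)$. Since $\psi\le0$, \eqref{eq differentiable} gives
\[\psi(z)-\Delta(z,m)\le-\Delta(z_m,m)\le C(m-m_0)^2\,.\]
Choosing $m-m_0=-\eta(z-z_0)$, with $\eta>0$ small and fixed, we bound $\psi(z)$ by a negative multiple of $(z-z_0)^2$. Since $x_0$ is interior, $|z-z_0|$ is comparable to $|x-x_0|$.

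We turn to the second item. Let $\tau_0=\tau_{t_0}(x_0)$. By \eqref{eq differentiable}, there is $s\in\R$ such that all maximum points $x$ of $W-\varphi_t$ satisfy
\[\tau_t(x)=\tau_0+s(t-t_0)+o(t-t_0)\,.\]
Take $t=p/q$ with $q$ odd, $q\to\infty$ and $|p-qt_0|\le2$. If $x$ is a maximum point, then so is the point $y$ of Lemma \ref{lem weight}. Hence $\tau_t(y)-\tau_t(x)=o(1/q)$, and \eqref{eq lattice} must hold with the plus sign. With $c=\tau_0-st_0$, this means that
\[\dist(qc+sp,\Z)\longrightarrow0\,.\]
Comparing two consecutive values of $p$, we get $s\in\Z$. Comparing $q$ with $q+2$, we then get $2c\in\Z$. Since $q$ is odd, $c\in\Z$. Finally, $s\ne0$ because $0<\tau_0<1$.
\end{proof}

Fix integers $s\neq0$ and $c$. For $t\in(0,\frac12)$, define a point $x(t)$ and a reflection $\iota_t$ fixing it by
\[\tau_t(x(t))=st+c\,,\qquad \tau_t(\iota_tx)=2(st+c)-\tau_t(x)\,.\]
Put $z(t)=\sin^2x(t)$. Call $t$ \emph{regular} if $0<z(t)<1$ and $z'(t)\ne0$. Near a regular value, define functions $\mu(z)$ and $\omega(z)$, the latter up to a constant, by
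\[\mu(z(t))=m(t)\,,\qquad \omega'(z)=\varphi_z(z,\mu(z))\,.\]
We regard $\omega$ also as a function of $x$. Then $h_t=\omega-\varphi_t$ has a critical point at $x(t)$. Let $\kappa(t)$ be the third derivative of $h_t$ at this point, taken with respect to $\tau_t$.

\begin{lemma}\label{lem kappa}
All but countably many $t\in(0,\frac12)$ are regular and satisfy $\kappa(t)\ne0$.
\end{lemma}

\begin{proof}
We have $z(t)=\sn^2(K(st+c),m(t))$. Since $c$ is an integer, this function is analytic and even near $t=0$, and $z_*=z(0)$ equals $0$ or $1$. Since $s\neq0$, we have $z''(0)\neq0$. In particular the non-regular values are isolated. Both $z$ and $m$ are analytic functions of $t^2$ with non-zero derivative at $0$. Therefore the function $\mu$ defined by small $t>0$ is analytic at $z_*$, with $\mu'(z_*)\ne0$.

Fix a regular $t$, and write $m=m(t)$ and $h=h_t$. Then
\[h_z=(\mu(z)-m)N(z)\,,\qquad N(z)=\frac1{2(1-\mu(z)z)(1-mz)}\,.\]
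Also $z_\tau^2=4K^2R(z)$, where
\begin{equation}\label{eq R}
R(z)=z(1-z)(1-mz)\,.
\end{equation}
Consequently $z_{\tau\tau}/z_\tau^2=R'/(2R)$. At $z=z(t)$ we have $h_z=0$, $h_{zz}=\mu'N$ and $h_{zzz}=\mu''N+2\mu'N'$. Hence
\[\kappa(t)=h_{zzz}z_\tau^3+3h_{zz}z_\tau z_{\tau\tau}
=z_\tau^3\,\mu'N\Big(\frac{\mu''}{\mu'}+\frac{2N'}N+\frac{3R'}{2R}\Big)\,.\]
The factor in front of the bracket is not zero. The bracket is a meromorphic function of $t$ on $(0,\frac12)$. As $t\to0$, its first two terms stay bounded, while the third is unbounded because $R(z_*)=0$. So its zeros are isolated.
\end{proof}

We can now finish the proof. There are countably many pairs $(s,c)$. We may thus choose an irrational $t_0$ as in Lemma \ref{lem mirror} which, for its own pair $(s,c)$, is regular with $\kappa(t_0)\ne0$. Then $x(t_0)=x_0$, and $v=x'(t_0)\ne0$.

Fix a small $\eta>0$, to be specified below, and let $d\to0$. For $i=-1,0,1$ there are fractions $t_{(i)}=p_i/q_i$ with
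\begin{equation}\label{eq fractions}
q_i\ \text{odd}\,,\qquad q_i\le\eta/d\,,\qquad t_{(i)}=t_0+(i+o(1))d\,.
\end{equation}
Indeed, the multiples of $2t_0$ are dense modulo $1$. So for every $\delta>0$, any sufficiently long run of consecutive odd integers contains a number $q$ for which $qt_0+i\eta$ is within $\delta$ of an integer $p$. We take such a run just below $\eta/d$, and let $\delta\to0$ slowly.

\begin{lemma}\label{lem reflection}
For every $B>0$ there is $\eta>0$ such that the following holds for small $d$. If $t$ is one of the fractions \eqref{eq fractions}, $|x-x_0|\le Bd$ and $\psi(x)\ge-Bd^2$, then the point $y$ of Lemma \ref{lem weight} is $\iota_tx$.
\end{lemma}

\begin{proof}
Write $t=p/q$. The constants below depend on $B$, but not on $\eta$ or $d$. By \eqref{eq partner} and Lemma \ref{lem mirror},
\[-c_0(y-x_0)^2\ge\psi(y)\ge\psi(x)-C_1d\,|y-x|\,.\]
Hence $|y-x_0|\le C_2d$. It follows that
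\[|\tau_t(y)-\tau_t(x)|\le C_3d\,,\qquad |\tau_t(y)+\tau_t(x)-2(st+c)|\le C_3d\,.\]
If $\eta<2/C_3$, then $C_3d<2/q$. The first inequality then excludes the minus sign in \eqref{eq lattice}. The quantity estimated in the second inequality therefore belongs to $\frac2q\Z$, and so it is zero.
\end{proof}

Let $\Psi=W-\omega$ near $x_0$, with the constant in $\omega$ chosen so that $\Psi(x_0)=0$. Since $x_0$ is a critical point of $h_{t_0}$,
\begin{equation}\label{eq Psi}
\Psi(x)=\psi(x)+O\big((x-x_0)^2\big)\,.
\end{equation}
The reflection $\iota_t$ changes the sign of $\tau_t(x)-st-c$. Thus $h_t(x)-h_t(\iota_tx)$ is twice the odd part of $h_t$ in this variable, which starts with the cubic term. In the situation of Lemma \ref{lem reflection}, inequality \eqref{eq partner} becomes
\begin{equation}\label{eq gain}
\Psi(\iota_tx)-\Psi(x)\ge h_t(x)-h_t(\iota_tx)=\kappa_1\big(x-x(t)\big)^3+O(d^4)\,,
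\end{equation}
where $\kappa_1=\frac13\kappa(t_0)\,\tau_{t_0}'(x_0)^3\ne0$. In the same range,
\begin{equation}\label{eq affine}
\iota_tx=2x(t)-x+O(d^2)\,.
\end{equation}

Starting from $x_0$, apply the reflections $\iota_{t_{(i)}}$ in the order $i=1,0,-1,1,0,-1$. Denote the successive points by $x_1,\dots,x_6$. We measure distances from $x_0$ in units of $vd$. Up to $o(1)$, the three mirrors are at $1,0,-1$, and the points move as
\[0\to2\to-2\to0\to2\to-2\to0\,.\]
By induction, \eqref{eq Psi} and \eqref{eq gain} show that Lemma \ref{lem reflection} applies at each step, with a constant $B$ independent of $\eta$. This determines our choice of $\eta$. In the same units, the differences $x-x(t)$ in \eqref{eq gain} are $-1,2,-1,-1,2,-1$. Their cubes add up to $12$, so
\[\Psi(x_6)\ge12\kappa_1v^3d^3+o(d^3)\,.\]
The order $i=-1,0,1,-1,0,1$ gives the opposite sign. Choosing the appropriate order, we obtain
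\[\Psi(x_6)\ge12|\kappa_1v^3|\,d^3+o(d^3)\,.\]

On the other hand, a composition of three point reflections of the line is an involution. So \eqref{eq affine} gives $x_6-x_0=O(d^2)$. Since $\psi\le0$, \eqref{eq Psi} yields $\Psi(x_6)\le Cd^4$. For small $d$ the two bounds are incompatible. Theorem \ref{thm estimate} is proved.

\section{Infinitesimal rigidity - proof of Theorem \ref{thm linear}}\label{sec linear}

We continue $f$ analytically in the variable $\zeta=\exp(ix)$ and study its singularities. The use of complex singularities of orbit sums follows \cite{PR}.

We recall some standard properties of the Jacobi functions \cite[Chapter XXII]{WW}. Let $\sigma=K(1-m)/K(m)$, and let $\Sigma_m$ be the segment with endpoints $\pm i\sqrt m/(1+\sqrt{1-m})$. The meromorphic function
\[\zeta_m(\tau)=\cn(K\tau)+i\sn(K\tau)\]
maps the cylinder $\{|\im\tau|<\sigma\}/4\Z$ conformally onto the complement $D_m$ of $\Sigma_m\cup\Sigma_m^{-1}$ in the Riemann sphere. It satisfies
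\begin{equation}\label{eq edge}
\zeta_m(v+i\sigma)=\frac{i\sqrt m\,\sn(Kv)}{1+\dn(Kv)}\,,\qquad \zeta_m(2+2i\sigma-\tau)=\zeta_m(\tau)\,.
\end{equation}
Thus the upper edge of the cylinder runs along the two banks of $\Sigma_m$. The map $\zeta_m$ is locally biholomorphic at the points of this edge, except where $v$ is an odd integer.

Write $D=D_{e^2}$ and $\Sigma=\Sigma_{e^2}$, and let $\pm\zeta_0$ be the endpoints of $\Sigma$, with $\im\zeta_0>0$. The four points $\pm\zeta_0^{\pm1}$ are the zeros of $1-e^2\sin^2x$. For $m=m(t)$ we have $D_m\subset D$. By \eqref{eq rotation} and \eqref{eq edge}, the upper edge passes through $\zeta_0$ at $v\equiv1\pm2t$ and through $-\zeta_0$ at $v\equiv-1\pm2t$, modulo $4$. It lies in $D$ exactly when $\dist(v,2\Z+1)<2t$.

\begin{lemma}\label{lem extension}
The function $f$ extends holomorphically to $D$.
\end{lemma}

\begin{proof}
Let $u=\tau(x,e^2)$, so that $D$ is a cylinder $|\im u|<\sigma_0$. Let $\sigma_*\in[0,\sigma_0]$ be the half-width of the largest symmetric subcylinder to which $f$ extends. Suppose that $\sigma_*<\sigma_0$. On the compact set $|\im u|\le\sigma_*$, the function $\tau_t$ is holomorphic and even in $t$ for small complex $t$, and $\tau_t=u+O(t^2)$. For $n\neq0$ put
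\[c_n(t)=\int_0^{2\pi}f(x)\exp\big(-\tfrac{\pi i}2n\tau_t(x)\big)\,\tau_t'(x)\,dx\,.\]
If $S_{p/q}f$ is constant and $q$ divides $n$, then $c_n(p/q)=0$. So $c_n$ vanishes at all the points $j/n$ with $0<|j|<\rho|n|$.

Take $0<\sigma_1<\sigma_*$, or $\sigma_1=0$ if $\sigma_*=0$. Shifting the contour to $|\im u|=\sigma_1$, we get
\[|c_n(t)|\le C(\sigma_1)\exp\big(-\tfrac\pi2|n|\sigma_1+C|n||t|^2\big)\,,\]
with $C$ independent of $\sigma_1$. Jensen's formula in a small disc $|t|\le\delta$ gives
\[|c_n(0)|\le\max_{|t|=\delta}|c_n(t)|\prod_{0<|j|\le\delta|n|}\frac{|j|}{\delta|n|}
\le\exp\Big(-|n|\big(\tfrac\pi2\sigma_1+2\delta-C\delta^2+o(1)\big)\Big)\,.\]
Fix $\delta$ with $2\delta>C\delta^2$, and take $\sigma_1$ close to $\sigma_*$. The numbers $c_n(0)$ are the Fourier coefficients of $f$ in the variable $u$. Hence $f$ extends beyond $|\im u|=\sigma_*$, a contradiction.
\end{proof}

For each rational $t$ of the theorem, $F_t=f\circ\zeta_{m(t)}$ is now holomorphic in the whole cylinder $|\im\tau|<\sigma$. There it satisfies
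\begin{equation}\label{eq complex sum}
\sum_{j=0}^{q-1}F_t(\tau+4jt)=\mathrm{const}\,.
\end{equation}

First take $t=\frac13$. If $\dist(v,2\Z)<\frac13$, then both numbers $v\pm\frac43$ are at distance less than $\frac23$ from $2\Z+1$. So $F_{1/3}$ is holomorphic near the two points $v\pm\frac43+i\sigma$. By \eqref{eq complex sum}, it continues holomorphically through $v+i\sigma$. This means that $f$ continues holomorphically across the open segment $\Sigma\setminus\{\pm\zeta_0\}$ from each of its two sides. Let $\Lambda$ be the difference of the two continuations.

\begin{lemma}\label{lem poles}
The function $\Lambda$ vanishes, and $f$ has at most a simple pole at $\zeta_0$.
\end{lemma}

\begin{proof}
Let $t=p/q\in(0,\rho)$ with $q$ odd, and let $\tau_\pm=1\pm2t+i\sigma$. These two points lie on one orbit of the shift by $4t$, and both are mapped to $\zeta_0$. Since $q$ is odd, no point of this orbit is mapped to $-\zeta_0$. By the previous paragraph, $F_t$ continues holomorphically through all the remaining points of the orbit. Hence, by \eqref{eq complex sum}, the function
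\[H(\xi)=F_t(\tau_-+\xi)+F_t(\tau_++\xi)\,,\qquad \im\xi<0\,,\]
extends holomorphically to a neighborhood of $\xi=0$.

Use $\xi\mapsto\zeta_m(\tau_-+\xi)$ as a local coordinate at $\zeta_0$. In this coordinate $\Sigma$ is the ray $\xi\le0$, and $f$ is a function $G(\xi)$ which is holomorphic off that ray. By \eqref{eq edge}, $\zeta_m(\tau_++\xi)=\zeta_m(\tau_--\xi)$. Therefore
\begin{equation}\label{eq G}
G(\xi)+G(-\xi)=\begin{cases}H(\xi)\,,&\im\xi<0\,,\\ H(-\xi)\,,&\im\xi>0\,.\end{cases}
\end{equation}
It follows that the jump of $G$ across the ray is $\pm(H(\xi)-H(-\xi))$. Thus $\Lambda$ is holomorphic at $\zeta_0$, and $\Lambda\circ j_t=-\Lambda$, where $j_t$ is the local involution $\xi\mapsto-\xi$.

The function $z=\sin^2x$ is a local coordinate at $\zeta_0$ which does not depend on $t$, and $z(\zeta_0)=z_1=1/e^2$. With $R$ as in \eqref{eq R}, we have
\[j_t(z)=z_1-(z-z_1)+\beta(t)(z-z_1)^2+\dots\,,\qquad \beta=\frac{z_{\tau\tau}}{z_\tau^2}=\frac{R'(z_1)}{2R(z_1)}\,.\]
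Since $d\beta/dm=-\frac12(1-mz_1)^{-2}$, we have $\beta'(t)\ne0$.

If $\Lambda\not\equiv0$, then $\Lambda=y^n$ for some local coordinate $y$ and some $n\ge1$. The relation $\Lambda\circ j_t=-\Lambda$ then forces $j_t$ to be $y\mapsto-y$ for all our $t$. This is impossible, because $\beta$ is strictly monotone. So $\Lambda\equiv0$, and $\zeta_0$ is an isolated singularity of $f$.

By \eqref{eq G}, the function $f+f\circ j_t$ is holomorphic at $\zeta_0$ for a dense set of $t\in(0,\rho)$. Its Laurent coefficients are integrals over a small circle, so they depend analytically on $t$. Hence the negative ones vanish for all $t\in(0,\rho)$. Differentiating in $t$, we see that $(f'\circ j_t)\,\partial_tj_t$ is holomorphic at $\zeta_0$. The factor $\partial_tj_t$ has a zero of order exactly two. So $f'$ has a pole of order at most two, and $f$ has at most a simple pole.
\end{proof}

The hypotheses of Theorem \ref{thm linear} are invariant under $x\mapsto-x$ and $x\mapsto\pi-x$. So the same conclusions hold along $\Sigma^{-1}$ and at the other three endpoints. Thus $f$ is a rational function of $\zeta$, with at most simple poles at the zeros of $1-e^2\sin^2x$ and no other poles. Consequently $(1-e^2\sin^2x)f$ is a Laurent polynomial in $\zeta$ of degree at most two. Theorem \ref{thm linear} follows.

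\section{Local rigidity - proof of Theorem \ref{thm main}}\label{sec main}

The following quantitative form of the first variation is of the same kind as the estimates in \cite{ADK,KS}.

\begin{lemma}\label{lem variation}
Fix $t=p/q\in(0,\frac12)$. Suppose that $f$ is small in $C^2$ and that the table \eqref{eq graph} has a $t$-caustic. Then
\[\osc S_tf\le C_t\|f\|_{C^1}^2\,.\]
The constant and the required smallness are locally uniform in the ellipse.
\end{lemma}

\begin{proof}
Let $L(x,x')=|P(x)-P(x')|$. Its mixed derivative $L_{12}$ is positive for $0<x'-x<2\pi$. Define $U$ by $U'(x')=L_2(g_t^{-1}x',x')$, and put
\[\Gamma(x,x')=L(x,x')+U(x)-U(x')\,.\]
By the reflection law, $\Gamma(x,g_tx)$ is constant. Also
\[\partial_{x'}\Gamma(x,x')=\int_{g_t^{-1}x'}^xL_{12}(y,x')\,dy\,.\]
So for some $c_1>0$ we have $\Gamma(x,x')\le\Gamma(x,g_tx)-c_1(x'-g_tx)^2$ whenever $0\le x'-x\le2\pi$.

Let $X=(x_j)$ be a polygon of type $t$ with $x_0=x$. Denote its length in $\gamma_f$ by $\mathcal L_f(X)$, and let $X(x)=(g_t^jx)$. Summing the last inequality over the sides, we get
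\begin{equation}\label{eq concave}
\mathcal L_0(X)\le\mathcal L_*-c_2|X-X(x)|^2\,,
\end{equation}
where $c_2>0$, and $\mathcal L_*=\mathcal L_0(X(x))$ does not depend on $x$.

Since $|\mathcal L_f-\mathcal L_0|\le C\|f\|$, the maximum of $\mathcal L_f$ over polygons with $x_0=x$ is attained near $X(x)$. There the sides are bounded away from zero, and
\[\mathcal L_f(X)=\mathcal L_0(X)+\sum_jf(x_j)\langle v_{j-1}-v_j,AP(x_j)\rangle+O(\|f\|^2)\,,\]
where $v_j$ is the unit vector from $P(x_j)$ to $P(x_{j+1})$. For $X=X(x)$, Joachimsthal's integral shows that all the scalar products equal one constant $2J>0$, depending only on the caustic. The sum over $j$ therefore equals
\[2J\,S_tf(x)+O\big(\|f\|_{C^1}|X-X(x)|\big)\,.\]
Together with \eqref{eq concave}, this gives
\[\max_{x_0=x}\mathcal L_f(X)=\mathcal L_*+2J\,S_tf(x)+O(\|f\|_{C^1}^2)\,.\]
Since $\gamma_f$ has a $t$-caustic, the left hand side does not depend on $x$.
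\end{proof}

Let $e_0$ be the eccentricity of $E$. Take $r$ and $\mathcal S$ from Theorem \ref{thm estimate} with $I=(0,\rho)$, and put $k=2r$. Suppose that no $Q$ and $\varepsilon$ work for this $k$. Then there are non-elliptic tables $\gamma_n\to E$ in $C^k$ such that $\gamma_n$ has a $\frac13$-caustic and all the $\frac pq$-caustics with $\frac pq<\rho$ and $q\le n$.

Fix five distinct points of $E$. Choose five points of $\gamma_n$ converging to them, and let $E_n$ be the conic through these points. For large $n$ it is an ellipse, and $E_n\to E$. In the principal axes of $E_n$, write $\gamma_n$ in the form \eqref{eq graph} over $E_n$, with a function $f_n$. Then $f_n\not\equiv0$ and $\|f_n\|_{C^{2r}}\to0$. Moreover, $f_n$ vanishes at five points which converge to five distinct limits. Denote the orbit sums for $E_n$ by $S_{t,n}$.

Let $t$ be $\frac13$ or a rational number in $(0,\rho)$. For large $n$, Lemma \ref{lem variation} gives
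\begin{equation}\label{eq osc}
\osc S_{t,n}f_n\le C_t\|f_n\|_{C^1}^2\,.
\end{equation}
We also have $\|(S_{t,n}f_n)^{(2r)}\|\le C_t\|f_n\|_{C^{2r}}$. Apply the Landau--Kolmogorov inequality $\|u^{(r)}\|^2\le C\|u\|\,\|u^{(2r)}\|$ to $u=S_{t,n}f_n-S_{t,n}f_n(0)$. We obtain
\[\|(S_{t,n}f_n)^{(r)}\|\le C_t\|f_n\|_{C^1}\|f_n\|_{C^{2r}}^{1/2}=o\big(\|f_n\|_{C^r}\big)\,.\]

Now normalize by setting $\tilde f_n=f_n/\|f_n\|_{C^r}$. The set $\mathcal S$ is finite, so Theorem \ref{thm estimate} and the last bound show that $\|\tilde f_n\|_{C^{r-1}}$ stays away from zero. By the Arzel\`a--Ascoli theorem, a subsequence converges in $C^{r-1}$ to a function $f\not\equiv0$.

Dividing \eqref{eq osc} by $\|f_n\|_{C^r}$ and passing to the limit, we find that $S_tf$ is constant for $t=\frac13$ and for every rational $t\in(0,\rho)$. By Theorem \ref{thm linear}, $(1-e_0^2\sin^2x)f$ is a trigonometric polynomial of degree at most two. It has five distinct zeros, so it vanishes identically. This contradiction proves Theorem \ref{thm main}.

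\section{Open Questions}\label{sec questions}

\begin{enumerate}
\item Does Theorem \ref{thm main} hold when $E$ is a circle? Theorem \ref{thm estimate} fails there, so a proof would have to use the nonlinear terms.

\item How large must $Q$ and $k$ be? A caustic of period $q$ constrains, roughly speaking, one Fourier mode out of every $q$. This suggests that the sum of the reciprocals of the periods is the relevant quantity.

\item Do finitely many caustics of rotation numbers $\frac1q$ suffice? Section \ref{sec estimate} uses fractions with arbitrary numerators in an essential way.

\item Can all the caustics in Theorem \ref{thm main} be taken in an arbitrary interval? In view of Theorem \ref{thm estimate}, this only requires the corresponding version of Theorem \ref{thm linear}.
\end{enumerate}

\end{document}
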